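\documentclass[12pt]{report}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}[chapter]
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\q}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
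\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title{On the decomposition of the category of $(\g,K)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Abstract}

We study all $(\g,K)$-modules of a real reductive group, with no condition on the infinitesimal character, and prove an analog of Bernstein's decomposition. The derived category has a semiorthogonal decomposition indexed by discrete series of Levi subgroups. Each piece is the derived category of a polynomial ring extended by a finite $2$-group, and projective modules have standard filtrations. We deduce the Hochschild homology of the Hecke algebra, a density theorem, and the extension groups between irreducible tempered modules. The same proof shows that the invariant functions on the scheme of commuting pairs in $\fk\times\p$ form a reduced ring, for every symmetric pair. We also disprove Yom Din's conjecture that the Casselman-Jacquet functor is exact on finitely generated modules.

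\setcounter{tocdepth}{0}
\tableofcontents

\chapter{Introduction}

Let $G(\R)$ be the group of real points of a connected reductive group, and let $(\g,K)$ be the associated complex pair. Our subject is the category $Mod(\g,K)$ of all $(\g,K)$-modules, and its subcategory $mod(\g,K)$ of modules finitely generated over $U(\g)$.

\section{The $p$-adic case}

Bernstein showed that the category of smooth representations of a reductive $p$-adic group is a product, indexed by cuspidal data (see \cite{Be}). Each factor has a projective generator, obtained by parabolic induction from a universal family of cuspidal representations. This generator is projective because parabolic induction has an exact right adjoint, a Jacquet functor. The decomposition underlies much of what is known about the Hecke algebra as a whole, for example its Hochschild homology \cite{So}.

\section{The Casselman-Jacquet functor}

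For real groups, Yom Din \cite{Y1} defined the Casselman-Jacquet functor $\cC$ on the whole of $Mod(\g,K)$, as the right adjoint of a Bernstein functor. He conjectured that it is exact on $mod(\g,K)$ \cite[Conjecture 9.1.2]{Y1}. This would be the real counterpart of the exactness used above.

On modules of finite length, and on their globalizations, the theory of this functor has since advanced considerably \cite{CGY,Y2,CWYZ,XY}. The conjecture about finitely generated modules is, however, false: for $SL_2$, the functor $\cC$ kills $U(\g)\otimes_{U(\fk)}\C$ (appendix \ref{app}). So a structure theory of $Mod(\g,K)$ needs a different source of projectivity.

\section{The approach}

We apply the Bernstein functor along a $\theta$-stable parabolic, and we apply it to a \emph{projective} module of the Levi subgroup. Vogan attached to every $K$-type $\tau$ a parabolic of this kind and a norm $|\tau|$. We obtain a module $\Delta_\tau$ with two properties. It contains no $K$-type of norm less than $|\tau|$. In the derived category, it differs from the projective module $P_\tau=U(\g)\otimes_{U(\fk)}\tau$ only by modules $P_\mu$ with $|\mu|<|\tau|$. Both properties come from one fact of convex geometry: $|\tau|$ is the distance from the infinitesimal character of $\tau$ to a zonotope. The endomorphisms of $\Delta_\tau$ are then computed by the naive Jacquet functor $V\mapsto V/\fn V$ of the Levi subgroup.

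\section{The main result}

Following Vogan, the $K$-types are partitioned into finite sets, which we call \emph{discrete data}. They correspond to conjugacy classes of discrete series of Levi subgroups. Enumerate them as $d_1,d_2,\dots$, with non-decreasing norm, and put $\Delta_n=\bigoplus_{\tau\in d_n}\Delta_\tau$. To $d_n$ are attached an affine space $Y_n$ of continuous parameters and an elementary abelian $2$-group $R_n$ acting on it, the $R$-group.

\begin{theorem*}[Theorem \ref{main}]
The algebra $B_n=\End(\Delta_n)^{op}$ is $O(Y_n)\rtimes R_n$, and $\Delta_n$ is projective over it. The functors
$$\Delta_n\otimes_{B_n}(\cdot):D^b(mod\,B_n)\to D^b(mod(\g,K))$$
are fully faithful, and their images form a semiorthogonal decomposition. Every $P_\tau$ has a finite filtration with subquotients $\Delta_n\otimes_{B_n}Q_n$, where the $Q_n$ are projective and are given by a reciprocity formula.
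\end{theorem*}

The decomposition is not a product, in contrast with the $p$-adic case. For $SL_2(\R)$ there is already a non-split sequence $0\to P_0\to P_2\to\Delta_2\to0$, in which the subscripts are weights of $SO(2)$ and the last term is a discrete series module.

Let $\cH$ be the Hecke algebra of $(\g,K)$, and let $\g=\fk\oplus\p$ be the Cartan decomposition.

\begin{corollary*}[Chapter \ref{cons}]\
\begin{enumerate}[(1)]
\item $HH_j(\cH)\simeq\bigoplus_n\bigoplus_{r\in R_n}\Omega^j(Y_n^r)^{R_n}$.
\item An element of $\cH$ with trace zero in every irreducible module is a sum of commutators.
\item The extension groups between irreducible tempered modules can be computed over the algebras $B_n$.
\item The ring of $K$-invariant functions on the scheme $\{(y,x)\in\fk\times\p\mid[y,x]=0\}$ is reduced.
\end{enumerate}
\end{corollary*}

Statement (2) is the analog of Kazhdan's density theorem \cite{Ka}, and (3) is the analog of the theorems of Meyer \cite{Me} and Opdam-Solleveld \cite{OS}. Statement (4) holds because the theorem is also true for the Cartan motion group, with the same algebras $B_n$. For the pair $(G\times G,G)$, it says that the invariants of the commuting scheme of $\g$ are reduced. That case was a long-standing problem, solved by Li, Nadler and Yun \cite{LNY} through Langlands duality.

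\section{Earlier work}

The norm, the parabolics, and the computation of $\fu$-cohomology on a lowest $K$-type are Vogan's \cite{Vo}. The proof of lemma \ref{koszul} is a form of his argument. Delorme \cite{D1} and Clozel-Delorme \cite{CD} determined the action of $\cH$ on the lowest $K$-types of principal series, so the algebras $B_n$ occur in their work. Filtrations by lowest $K$-types were used for the Paley-Wiener space by Delorme \cite{D2}, for group $C^*$-algebras by Higson \cite{Hi} and Afgoustidis \cite{Af}, and for the Casselman algebra by Bradd \cite{Br}. These works describe the layers of such filtrations. Statement (2) needs only the layers, and is therefore close to them. What is new here, as far as we know, is the homological statement that the layers are glued as in a highest weight category, over all infinitesimal characters at once.

At one regular infinitesimal character, standard filtrations are available through localization; see \cite{BV}. Our formalism is that of Kleshchev's affine highest weight categories \cite{Kl}. For coherent sheaves, zonotopes and Koszul complexes are used in a similar way by \v Spenko and Van den Bergh \cite{SvB}, and there is a related structure on the nilpotent cone due to Bezrukavnikov \cite{Bz}. The idea of deducing reducedness from a semiorthogonal decomposition is taken from \cite{LNY}.

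\chapter{Setting and Notations}

\section{Setting}

We fix the following data:
\begin{itemize}
\item $G$, a connected reductive group over $\C$.
\item $\theta$, an involution of $G$, with $K=G^\theta$ and $\g=\fk\oplus\p$.
\item $G(\R)$, the corresponding real form, with maximal compact subgroup $K(\R)$.
\item A symmetric bilinear form on $\g$, invariant under $G$ and $\theta$, and negative definite on the compact real form. We use it to identify $\p$ with $\p^*$, and similarly for other subspaces.
\end{itemize}

We treat two cases together. In the \textbf{real case}, modules are taken over $\g$ with its usual bracket. In the \textbf{motion case}, the bracket is changed to vanish on $\p\times\p$, so that a $(\g,K)$-module is a $K$-equivariant $S(\p)$-module. A $\theta$-stable subalgebra of $\g$ is a subalgebra for both brackets. Roots and centralizers always refer to the usual bracket. Unless a case is named, a statement concerns both.

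\section{Notations}

A $K$-type is an irreducible algebraic $K$-module. For a finite-dimensional $K$-module $E$, put $P_E=U(\g)\otimes_{U(\fk)}E$. Then $\Hom(P_E,V)=\Hom_K(E,V)$, so $P_E$ is projective. The category $mod(\g,K)$ is Noetherian, of global dimension at most $\dim\p$. Each $K$-isotypic component of one of its objects is finitely generated over the center of $U(\g)$ in the real case, and over $S(\p)^K$ in the motion case.

The Hecke algebra is $\cH=U(\g)\otimes_{U(\fk)}\cH(K)$, where $\cH(K)=\bigoplus_\tau\End(\tau)$ is the algebra of $K$-finite distributions on $K(\R)$. The $(\g,K)$-modules are the $\cH$-modules $V$ with $\cH V=V$ \cite[Chapter I]{KV}. We choose rank one idempotents $e_\tau\in\End(\tau)$, so that $\cH e_\tau=P_\tau$. Inversion gives an anti-automorphism of $\cH$, which exchanges left and right modules and takes $\tau$ to $\tau^*$.

We write $O(Y)$ for the regular functions on $Y$. Complexes are indexed cohomologically.

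\chapter{Summary}

The argument has the following steps.
\begin{enumerate}[(1)]
\item We describe Vogan's norm as a distance, and prove three inequalities (lemma \ref{convex}).
\item We construct $\Delta_\tau$ by the Bernstein functor. It is projective, in the derived sense, among modules having no $K$-type of norm less than $|\tau|$ (proposition \ref{standard}).
\item We compute the homomorphisms between the $\Delta_\tau$ of a given norm, and show that these modules are projective over their endomorphism algebras (proposition \ref{endo}).
\item We deduce the decomposition (theorem \ref{main}) and its consequences (chapter \ref{cons}).
\end{enumerate}

\chapter{The norm of a $K$-type}

In this chapter we collect the convex geometry that we need.

\section{Definition}

Fix a maximal torus $T\subset K$, and let $\ft^*_\R$ be the Euclidean space spanned by its characters. For a $T$-stable subspace $\mathfrak v\subset\g$, let $\Phi(\mathfrak v)$ be the multiset of its non-zero weights, and $\rho(\mathfrak v)$ their half-sum. Put
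$$\Sigma=\Big\{\sum_{\beta\in\Phi(\p)}c_\beta\beta\ \Big|\ 0\le c_\beta\le\tfrac12\Big\},\qquad h(x)=\max_{y\in\Sigma}\langle x,y\rangle.$$
The polytope $\Sigma$ is stable under $N_K(T)$ and under $-1$. For $\xi\in\ft_\R^*$, let $\Lambda(\xi)$ be $\xi$ minus the point of $\Sigma$ nearest to $\xi$.

The infinitesimal characters of the $\fk$-constituents of a $K$-type $\tau$ form one $N_K(T)$-orbit in $\ft^*_\R$.

\begin{definition}
If $\xi$ lies in this orbit, we call $\Lambda(\xi)$ a \textbf{parameter} of $\tau$, and $|\tau|=|\Lambda(\xi)|$ the \textbf{norm} of $\tau$.
\end{definition}

There are finitely many $K$-types of norm below a given bound, and $|\tau^*|=|\tau|$.

\section{Three inequalities}

Fix $\lambda\in\ft^*_\R$. Let $L$ be its centralizer in $G$, let $K_L=L^\theta$, and let $\Sigma_L$ be the polytope of $(L,\theta)$. Let $\fu$ and $\bar\fu$ be the sums of the weight spaces on which $\lambda$ is positive and negative, respectively. Put $\bar\q=\fl+\bar\fu$. For $y\in\Sigma$ we have
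\begin{equation}\label{face}
\Lambda(\lambda+y)=\lambda\iff\langle\lambda,y\rangle=h(\lambda)\iff y\in\rho(\fu\cap\p)+\Sigma_L.
\end{equation}

\begin{lemma}\label{convex}
Suppose that $\Lambda(\xi)=\lambda$.
\begin{enumerate}[(a)]
\item $\langle\xi,\alpha\rangle>0$ for all $\alpha\in\Phi(\fu\cap\fk)$.
\item If $\beta$ is a weight of $\wedge^b(\fu\cap\p)$ with $b>0$, then $|\Lambda(\xi-\beta)|<|\lambda|$.
\item If $\beta$ is a weight of $S^m(\fu\cap\p)$ and $\gamma\perp\lambda$, then $|\Lambda(\xi+\gamma+\beta)|\ge|\lambda|$. Equality implies that $m=0$ and $\Lambda(\xi+\gamma)=\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi=\lambda+y$.

(a) Since $s_\alpha y\in\Sigma$, we have $\langle\lambda,s_\alpha y\rangle\le\langle\lambda,y\rangle$. As $\langle\lambda,\alpha\rangle>0$, this gives $\langle y,\alpha\rangle\ge0$.

(b) By (\ref{face}), $y-\beta\in\Sigma$. So the distance from $\xi-\beta$ to $\Sigma$ is at most $|\lambda|$. Equality would make $y-\beta$ the nearest point. This contradicts (\ref{face}), because $\langle\lambda,y-\beta\rangle<h(\lambda)$.

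(c) Write $\xi+\gamma+\beta=\lambda'+y'$, with $\lambda'=\Lambda(\xi+\gamma+\beta)$. Since $\langle y',\lambda\rangle\le h(\lambda)=\langle y,\lambda\rangle$, we get $\langle\lambda',\lambda\rangle\ge|\lambda|^2+\langle\beta,\lambda\rangle$. For $\lambda\neq0$ apply the Cauchy-Schwarz inequality. For $\lambda=0$ we have $\fu=0$, and the claim is clear.
\end{proof}

\begin{remark}\label{vogan}
Let $\mu$ be a highest weight of $\tau$ and let $\xi=\mu+\rho_c$. Choose positive roots of $\ft$ in $\g$ making $\mu+2\rho_c$ dominant, with half-sum $\rho$. Vogan's parameter is the projection of $\mu+2\rho_c-\rho$ to the closed dominant chamber (\cite[\S5.3]{Vo}, \cite[\S2]{SV}). It equals $\Lambda(\xi)$, for the following reason.

The point $\Lambda(\xi)$ is the unique minimum of $\frac12|x-\xi|^2+h(x)$, and it is $\fk$-dominant by (a). Define $h_\fk$ like $h$, with $\fk$ in place of $\p$. The function $h_\fk(x)-\langle\rho_c,x\rangle$ is non-negative and vanishes at $\fk$-dominant points. So $\Lambda(\xi)$ also minimizes $\frac12|x-\mu-2\rho_c|^2+(h+h_\fk)(x)$. Since $h+h_\fk$ is invariant under the Weyl group of $(\g,\ft)$, this minimum lies in the dominant chamber. There $h+h_\fk=\langle\rho,\cdot\rangle$.
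\end{remark}

\chapter{The Bernstein functor and standard modules}

In this chapter we construct the modules $\Delta_\tau$. We keep $\lambda$ fixed, and put $S=\dim(\fu\cap\fk)$.

\section{The Bernstein functor}

Let $\Pi$ be the Bernstein functor from $(\g,K_L)$-modules to $(\g,K)$-modules. This is $Av^{K_L}_K$ in \cite{Y1}. We use the same letter for its version with $\fk$ in place of $\g$. The left derived functor $L\Pi$ is bounded, and its cohomology commutes with direct limits. It commutes with restriction from $\g$ to $\fk$, and with $U(\g)\otimes_{U(\fk)}(\cdot)$ \cite[Chapter II]{KV}.

For an irreducible $K_L$-module $F$, on which we let $\bar\fu$ act by zero, put
$$b(F)=L\Pi\big(U(\fk)\otimes_{U(\bar\q\cap\fk)}F\big)[-S].$$
Let $\eta$ be an infinitesimal character of $F$. The Bott-Borel-Weil theorem \cite[Chapter IV]{KV} says the following.
\begin{itemize}
\item The cohomology of $b(F)$ is finite-dimensional and lies in degrees $\ge0$. Its $K$-types have infinitesimal character $\eta-\rho(\fu\cap\fk)$.
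\item If $\eta-\rho(\fu\cap\fk)$ is positive on $\Phi(\fu\cap\fk)$, then $b(F)$ lies in degree $0$. It is induced from the irreducible $K_LK^0$-module whose $(\fu\cap\fk)$-invariants are $F\otimes\wedge^{top}(\fu\cap\fk)^*$.
\end{itemize}

\begin{definition}
$F$ is \textbf{of type $\lambda$} if $\eta\in\lambda+\rho(\fu)+\Sigma_L$.
\end{definition}

This does not depend on the choice of $\eta$. By (\ref{face}), it means that $\Lambda(\eta-\rho(\fu\cap\fk))=\lambda$. It also means that the parameter of $F$, as a $K_L$-type, is the central element $\lambda+\rho(\fu)$.

\begin{lemma}\label{bij}
The map $F\mapsto b(F)$ is a bijection from the $K_L$-types of type $\lambda$ onto the $K$-types with parameter $\lambda$.
\end{lemma}

\begin{proof}
Fix positive roots for $\fk$ containing $\Phi(\fu\cap\fk)$. By lemma \ref{convex}(a) and highest weight theory, the $F$ of type $\lambda$ correspond to the irreducible $K_LK^0$-modules all of whose dominant infinitesimal characters $\xi$ satisfy $\Lambda(\xi)=\lambda$. By the same lemma, every $K$-type with parameter $\lambda$ has a dominant $\xi$ of this kind. The group $K/K^0$ acts on the dominant chamber, compatibly with $\Lambda$, and the stabilizer of $\lambda$ is $K_LK^0/K^0$. So the claim follows from Clifford theory.
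\end{proof}

\section{Standard modules}

For an $(\fl,K_L)$-module $W$, on which we let $\bar\fu$ act by zero, put
$$\cL(W)=L\Pi\big(U(\g)\otimes_{U(\bar\q)}W\big)[-S].$$
We write $P^L_F=U(\fl)\otimes_{U(\fl\cap\fk)}F$.

\begin{lemma}\label{ktypes}\
\begin{enumerate}[(a)]
\item $H^i\cL(W)=0$ for $i<0$, for every $W$.
\item Let $W=P_F^L$, with $F$ of type $\lambda$. All $K$-types in $H^*\cL(W)$ have norm at least $|\lambda|$, and those of norm $|\lambda|$ have parameter $\lambda$. For $F'$ of type $\lambda$, the natural map
$$\Hom_{K_L}(F',W)\to\Hom_K(b(F'),H^0\cL(W))$$
is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
By the PBW theorem, the $(\fk,K_L)$-module $U(\g)\otimes_{U(\bar\q)}W$ has an increasing exhaustive filtration, natural in $W$, with subquotients
$$U(\fk)\otimes_{U(\bar\q\cap\fk)}\big(S^m(\fu\cap\p)\otimes W\big),\qquad m\ge0.$$
The natural map in (b) comes from the inclusion of the term $m=0$. We refine the filtration so that $\bar\fu\cap\fk$ acts trivially on the second factor. Then $\cL(W)$ is built, over $K$, from the complexes $b(F'')$, where $F''$ runs over the constituents of the $K_L$-modules $S^m(\fu\cap\p)\otimes W$. This proves (a).

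In (b) we have $W=S(\fl\cap\p)\otimes F$ as a $K_L$-module. So $F''$ has infinitesimal character $\eta+\gamma+\beta$, with $\gamma$ and $\beta$ as in lemma \ref{convex}(c). That lemma shows that the $K$-types of $b(F'')$ have norm greater than $|\lambda|$, unless $m=0$ and $F''$ is of type $\lambda$. The remaining terms are described by lemma \ref{bij}.
\end{proof}

\begin{lemma}\label{koszul}
Let $F$ be of type $\lambda$, and $\tau=b(F)$. The cone of the natural map $P_\tau\to\cL(P^L_F)$ lies in the triangulated subcategory generated by the $P_\mu$ with $|\mu|<|\tau|$.
\end{lemma}

\begin{proof}
Put $\mathfrak s=(\fl\cap\fk)+\bar\fu=(\bar\q\cap\fk)\oplus(\bar\fu\cap\p)$. Then
$$U(\g)\otimes_{U(\bar\q)}P^L_F=U(\g)\otimes_{U(\mathfrak s)}F.$$
The Koszul complex of $\mathfrak s$ relative to $\bar\q\cap\fk$ gives a finite resolution of this module, with terms
$$U(\g)\otimes_{U(\bar\q\cap\fk)}\big(\wedge^j(\bar\fu\cap\p)\otimes F\big),\qquad j\ge0.$$
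Apply $L\Pi[-S]$. The term $j=0$ gives $P_\tau$. A term with $j>0$ gives an iterated extension of complexes $U(\g)\otimes_{U(\fk)}b(F'')$, where $F''$ is a constituent of $\wedge^j(\bar\fu\cap\p)\otimes F$. Such an $F''$ has infinitesimal character $\eta-\beta$, with $\beta$ a weight of $\wedge^j(\fu\cap\p)$. By lemma \ref{convex}(b), the $K$-types of $b(F'')$ have norm less than $|\lambda|$.
\end{proof}

\begin{definition}
The \textbf{standard module} $\Delta_\tau$ is the largest quotient of $P_\tau$ having no $K$-type of norm less than $|\tau|$.
\end{definition}

\begin{proposition}\label{standard}
Let $F,F'$ be of type $\lambda$, and put $\tau=b(F)$, $\tau'=b(F')$.
\begin{enumerate}[(a)]
\item $\cL(P^L_F)\simeq\Delta_\tau$. In particular, it lies in degree $0$.
\item If the cohomology of a complex $V$ has no $K$-type of norm less than $|\tau|$, then $\RHom(\Delta_\tau,V)=\Hom_K(\tau,V)$.
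\item The functor $\cL$ gives a bijection $\Hom(P^L_{F'},P^L_F)\to\Hom(\Delta_{\tau'},\Delta_\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $C=\cL(P^L_F)$. By lemma \ref{koszul}, assertion (b) holds with $C$ in place of $\Delta_\tau$. By lemma \ref{ktypes}, it applies to $V=H^i(C)$ for every $i$.

Let $i$ be maximal with $H^i(C)\ne0$. The map $C\to H^i(C)[-i]$ is a non-zero class of degree $-i$ in $\RHom(C,H^i(C))$. This complex lies in degree $0$, so $i=0$. By lemma \ref{ktypes}(a), $C$ is therefore a module. Both $C$ and $\Delta_\tau$ represent $\Hom_K(\tau,\cdot)$ on the category of modules having no $K$-type of norm less than $|\tau|$. This proves (a) and (b).

By (b), $\Hom(\Delta_{\tau'},\Delta_\tau)=\Hom_K(\tau',\Delta_\tau)$. Under this identification, the map in (c) is the bijection of lemma \ref{ktypes}(b), by naturality in $W$.
\end{proof}

\chapter{The Jacquet functor and endomorphisms}

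In this chapter we compute the homomorphisms that appear in proposition \ref{standard}(c).

\section{Fine $K$-types}

Suppose in this section that $G(\R)$ is quasi-split. Let $\fa\subset\p$ be a Cartan subspace defined over $\R$. Put $M=Z_K(\fa)$, $N=N_K(\fa)$ and $W=N/M$. The group $M$ is abelian.

For a restricted root $\alpha$, let $\g_{(\alpha)}$ be the derived algebra of the centralizer of $\ker\alpha$. Its real form is $\mathfrak{sl}_2(\R)$, $\mathfrak{sl}_2(\C)$ or $\mathfrak{su}(2,1)$. A $K$-type is \textbf{fine} if, for every $\alpha$, the algebra $\fk\cap\g_{(\alpha)}$ acts on it with weights in $\{0,\pm1\}$ in the first case, and trivially in the other two. Here the weights on $\p\cap\g_{(\alpha)}$ are normalized to be $\pm2$.

We use two results of Vogan \cite[\S4.3, \S5.3]{Vo}, keeping remark \ref{vogan} in mind.
\begin{enumerate}[(V1)]
\item A $K$-type of an arbitrary $(G,\theta)$ has a central parameter if and only if $G(\R)$ is quasi-split and the $K$-type is fine.
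\item Let $\delta$ be a character of $M$ occurring in a fine $K$-type, and let $\cF(\delta)$ be the set of fine $K$-types containing it. Each of them restricts to $M$ as the multiplicity-free sum of the $W$-conjugates of $\delta$. Let $W_\delta^0$ be generated by the reflections $s_\alpha$ such that either $\g_{(\alpha)}$ is not of type $\mathfrak{sl}_2(\R)$, or $\delta$ is trivial on the image of $-1\in SL_2(\R)$. Then $W^0_\delta$ is normal in the stabilizer $W_\delta$, the quotient $R_\delta$ is an elementary abelian $2$-group, and $|\cF(\delta)|=|R_\delta|$.
\end{enumerate}

In the real case, let $\fn$ be the sum of the positive restricted root spaces. The Iwasawa decomposition gives $P_E/\fn P_E=S(\fa)\otimes E$, where we shift the action of $\fa$ by the half-sum of the positive roots, as usual. So the Jacquet functor defines a map, compatible with composition,
$$\gamma:\Hom(P_E,P_{E'})\to S(\fa)\otimes\Hom_M(E,E').$$
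In the motion case, the source is the space of $K$-equivariant polynomial maps $\p\to\Hom(E,E')$, and we let $\gamma$ be restriction to $\fa$. The motion case of $\gamma$ is the associated graded of the real case.

The next statement is essentially known \cite{D1,CD}. We give a proof, in the manner of \cite{Bro,Od}, since we need both cases.

\begin{proposition}\label{hc}
For fine $E,E'$, the map $\gamma$ is a bijection onto $(S(\fa)\otimes\Hom(E,E'))^N$.
\end{proposition}

\begin{proof}
Step 1: Semisimple real rank one. Here we allow $E,E'$ to be reducible. We have $K=MK'$, where $K'$ is the connected subgroup with Lie algebra $\fk\cap[\g,\g]$. So the statement follows from the one for $([\g,\g],K')$, by tensoring with the symmetric algebra of the central part of $\p$ and taking $M$-invariants.

If $K'$ acts trivially on $E$ and $E'$, the statement is the theorem of Chevalley and Harish-Chandra. Otherwise we are in $\mathfrak{sl}_2(\R)$, and may take $E,E'$ to be characters $m,m'\in\{0,\pm1\}$. Let $h,e,f$ be the standard basis, and put
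\begin{equation}\label{sl2}
\kappa=-i(e-f),\qquad x_\pm=h\pm i(e+f)=h\pm(2ie+\kappa).
\end{equation}
Let $\nu\in S(\fa)$ be the shifted coordinate, which is $h-1$ in the real case and $h$ in the motion case.

If $m-m'$ is odd, both sides vanish. If $m=m'$, the source consists of the polynomials in the Casimir element, and maps onto $\C[\nu^2]$. If $m=\pm1$ and $m'=\mp1$, the source is freely generated over these polynomials by $x_\pm\otimes1$. By (\ref{sl2}) this generator maps to $\nu$, and the target is $\nu\C[\nu^2]$.

Step 2: The motion case. The map $\gamma$ is injective, since $K\fa$ is dense in $\p$. Let $\phi:\fa\to\Hom(E,E')$ be polynomial and $N$-equivariant. It extends equivariantly to the regular semisimple locus $K\times^N\fa^{reg}$, and so gives a rational map on $\p$.

Let $x\in\fa$ lie on exactly one root hyperplane, and let $K_x,\g_x,\p_x$ be its centralizers. By step 1, $\phi$ extends to a $K_x$-equivariant polynomial map on $\p_x$. The map $K\times^{K_x}\p_x\to\p$ is \'etale at $(k,y)$ whenever $\operatorname{ad}y$ is invertible on $\g/\g_x$. Hence our rational map is regular at every element whose semisimple part is conjugate to $x$. The elements not yet covered form a set of codimension at least $2$, because $\p\to\fa/W$ is flat \cite{KR}. So the rational map is polynomial.

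Step 3: The real case. For a simple root $\alpha$, the functor $V\mapsto V/\fn V$ factors through the Jacquet functor of the corresponding Levi subgroup of semisimple real rank one. The latter takes $P_E$ to the analogous module of the Levi subgroup, up to a twist fixed by $s_\alpha$. By step 1, the image of $\gamma$ is invariant under $s_\alpha$, and hence under $N$. By step 2, the associated graded of $\gamma$ is bijective. So $\gamma$ is bijective.
\end{proof}

\section{Discrete data}

We return to a general $(G,\theta)$. Choose one $\lambda$ in each $N_K(T)$-orbit of parameters of $K$-types. By (V1), the group $L(\R)$ is quasi-split and the $K_L$-types of type $\lambda$ are fine. We apply the notation $\fa,M,N,W$ of the previous section to $L$. The parameter of a fine $K_L$-type is determined by the action of the center of $\fl$ intersected with $\fk$, which lies in the Lie algebra of $M$. So the $K_L$-types of type $\lambda$ form a disjoint union of sets $\cF(\delta)$.

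\begin{definition}
A \textbf{discrete datum} is a set of $K$-types of the form $d=\{b(F)\mid F\in\cF(\delta)\}$. We put
$$|d|=|\lambda|,\quad Y_d=\fa^*/W^0_\delta,\quad R_d=R_\delta,\quad\Delta_d=\bigoplus_{\tau\in d}\Delta_\tau,\quad B_d=\End(\Delta_d)^{op}.$$
\end{definition}

By lemma \ref{bij}, the discrete data partition the set of $K$-types. The variety $Y_d$ is an affine space, since $W^0_\delta$ is generated by reflections.

\begin{proposition}\label{endo}\
\begin{enumerate}[(a)]
\item For $\tau\in d$, the $K$-types of $\Delta_\tau$ of norm $|d|$ are exactly the elements of $d$.
\item $B_d\simeq O(Y_d)\rtimes R_d$.
\item Every $K$-isotypic component of $\Delta_d$ is a finitely generated projective $B_d$-module.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F,F'$ be of type $\lambda$. By propositions \ref{standard}(c) and \ref{hc},
$$\Hom(\Delta_{b(F)},\Delta_{b(F')})=(S(\fa)\otimes\Hom_M(F,F'))^N.$$
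This vanishes unless $F$ and $F'$ lie in the same set $\cF(\delta)$. Suppose they do. The stabilizer of $\delta$ in $N$ acts on the $\delta$-line of $F$ by a character $\chi_F$. By (V2), the space above is the space of polynomials on $\fa^*$ transforming under $W_\delta$ by $\chi_F/\chi_{F'}$. It is non-zero, since $W_\delta$ acts faithfully. With lemma \ref{ktypes}(b), this proves (a).

Let $s_\alpha$ be one of the generators of $W_\delta^0$. The algebra $\fk\cap\fl_{(\alpha)}$ kills the $\delta$-line of $F$; in the case of $\mathfrak{sl}_2(\R)$, this is because the only even weight available is $0$. So $\chi_F/\chi_{F'}$ is a character of $R_d$. If it is trivial, the motion case of proposition \ref{hc} gives a non-zero homomorphism of degree $0$, and so $F\simeq F'$. Since $|\cF(\delta)|=|R_d|$, every character of $R_d$ therefore occurs exactly once as $\chi_F/\chi_{F'}$, for fixed $F'$. Hence
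$$\End(\Delta_d)\simeq\big(O(Y_d)\otimes\End\C[R_d]\big)^{R_d}\simeq O(Y_d)\rtimes R_d.$$
This algebra is isomorphic to its opposite, which proves (b). It is Noetherian and has finite global dimension.

For (c), put $P=\bigoplus_{F\in\cF(\delta)}P^L_F$. This is a right $B_d$-module, and $\cL(P)=\Delta_d$. Homogeneous generators of $S(\fa)^W\subset B_d$ act on $P$, and their symbols are generators of $S(\fl\cap\p)^{K_L}$. By the Kostant-Rallis theorem \cite{KR}, each isotypic component of $P$ is therefore free of finite rank over $S(\fa)^W$. So it is maximal Cohen-Macaulay over the polynomial ring $O(Y_d)$. Hence it is projective over $O(Y_d)$, and so over $B_d$.

Let $X$ be a $B_d$-module, with a finite projective resolution $X^\bullet$. Then $P\otimes_{B_d}X^\bullet$ resolves $P\otimes_{B_d}X$, and its terms are summands of direct sums of copies of $P$. Therefore
\begin{equation}\label{tensor}
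\cL(P\otimes_{B_d}X)\simeq\Delta_d\otimes^L_{B_d}X.
\end{equation}
By lemma \ref{ktypes}(a), the left side has no cohomology in negative degrees. So $\Delta_d$ is flat over $B_d$. Its isotypic components are finitely generated over the center of $U(\g)$, or over $S(\p)^K$, and these act through $B_d$. So they are finitely generated and flat over $B_d$, hence projective.
\end{proof}

\chapter{The main statement}

In this chapter we assemble the standard modules into a decomposition of the category.

\section{The chain of ideals}

Enumerate the discrete data as $d_1,d_2,\dots$, with non-decreasing norm, and write $\Delta_n,B_n,Y_n,R_n$ accordingly. Put
$$e_n=\sum_{\tau\in d_n}e_\tau,\qquad J_n=\cH(e_1+\dots+e_n)\cH,\qquad\cH_n=\cH/J_{n-1}.$$
An $\cH_n$-module is a $(\g,K)$-module containing no $K$-type from $d_1,\dots,d_{n-1}$. By proposition \ref{endo}(a), $\Delta_n$ is such a module. Hence
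$$\Delta_n=\cH_ne_n,\qquad B_n=e_n\cH_ne_n.$$
Put $\Delta'_n=e_n\cH_n$.

Let $J$ be the ideal generated by the $e_\mu$ with $|\mu|<r$. By proposition \ref{endo}(a), two $K$-types $\tau,\tau'$ of norm $r$ lie in the same datum if and only if $e_{\tau'}(\cH/J)e_\tau\neq0$. So $\tau\mapsto\tau^*$ permutes the discrete data, and all our results have versions for right modules. In these versions, $\Delta'_n$ plays the role of $\Delta_n$. For a complex $V$ of $(\g,K)$-modules, put
$$Q_n(V)=\Delta'_n\otimes^L_\cH V\in D(B_n).$$

\begin{theorem}\label{main}\
\begin{enumerate}[(a)]
\item $B_n\simeq O(Y_n)\rtimes R_n$, and $\Delta_n$, $\Delta_n'$ are projective over $B_n$.
\item The functor $\Delta_n\otimes_{B_n}(\cdot):D^b(mod\,B_n)\to D^b(mod(\g,K))$ is $t$-exact and fully faithful. For $m<n$ there are no non-zero morphisms from the $m$-th image to the $n$-th.
\item Every $V\in D^b(mod(\g,K))$ has a finite filtration by distinguished triangles, whose $n$-th subquotient is $\Delta_n\otimes_{B_n}Q_n(V)$. Thus the images in (b) form a semiorthogonal decomposition.
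\item The filtration of $P_\tau$ by the submodules $J_nP_\tau$ is finite. Its $n$-th subquotient is $\Delta_n\otimes_{B_n}\Delta'_ne_\tau$, and the multiplicity module $\Delta'_ne_\tau$ is finitely generated and projective. Multiplication gives isomorphisms
$$\Delta_n\otimes_{B_n}\Delta'_n\simeq J_n/J_{n-1}.$$
\end{enumerate}
\end{theorem}

Part (d) is a form of BGG reciprocity: the multiplicity of a standard module in $P_\tau$ is the multiplicity of $\tau$ in the corresponding right standard module.

\begin{proof}
Part (a) is proposition \ref{endo} and its version for right modules.

By lemma \ref{koszul} and its right version, if the cohomology of $V$ consists of $\cH_n$-modules, then
\begin{equation}\label{key}
\RHom(\Delta_n,V)=e_nV=Q_n(V).
\end{equation}
In particular, $\RHom(\Delta_m,\Delta_n)=e_m\Delta_n$ for $m\le n$. This is $0$ for $m<n$ and $B_n$ for $m=n$. Since $B_n$ has finite global dimension, it generates $D^b(mod\,B_n)$ as a thick subcategory. This proves (b).

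Similarly, $Q_m(\Delta_n)=e_m\Delta_n$ for $m\le n$. For $m\ge n$, the right module $\Delta'_m$ is an $\cH_n$-module, and lemma \ref{koszul} gives $Q_m(\Delta_n)=\Delta'_me_n$. Hence
\begin{equation}\label{orth}
Q_n(\Delta_n)=B_n,\qquad Q_m(\Delta_n)=0\quad\text{for }m\ne n.
\end{equation}

We have $Q_n(P_\tau)=\Delta'_ne_\tau$. This is finitely generated and projective over $B_n$, and vanishes when $|d_n|>|\tau|$. The $P_\tau$ generate $D^b(mod(\g,K))$ as a thick subcategory. So for $V$ in this category, $Q_n(V)$ lies in $D^b(mod\,B_n)$, and is zero for almost all $n$.

We prove (c) by induction on the number of non-zero $Q_n(V)$. If $V\ne0$, let $n$ be minimal such that $e_nV$ has non-zero cohomology. By (\ref{key}), $Q_m(V)=0$ for $m<n$, and $Q_n(V)\neq0$. In particular, $V=0$ if all the $Q_m(V)$ vanish. Consider the counit
$$\Delta_n\otimes_{B_n}\RHom(\Delta_n,V)\to V,$$
and let $V'$ be its cone. By (\ref{key}), the counit becomes an isomorphism after applying $Q_n$. So its source is $\Delta_n\otimes_{B_n}Q_n(V)$, and $Q_n(V')=0$. By (\ref{orth}), $Q_m(V')=Q_m(V)$ for $m\ne n$. The induction hypothesis applies to $V'$.

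Take $V=P_\tau$. All the subquotients in (c) lie in degree $0$, so we obtain a filtration by submodules $V_n$. The module $V_n$ is generated by $(e_1+\dots+e_n)V_n$, because this holds for its subquotients. The quotient $P_\tau/V_n$ is an $\cH_{n+1}$-module. Hence $V_n=J_nP_\tau$. The counit maps are the multiplication maps, and $\cH$ is a direct sum of left modules $P_\tau$. This proves (d).
\end{proof}

\begin{remark}
The data $d$ and the algebras $B_d$ are the same in the real case and in the motion case. So the theorem is also a homological form of the Mackey analogy of \cite{Hi,Af}.
\end{remark}

\chapter{Consequences}\label{cons}

In this chapter we prove the four statements listed in the introduction.

\section{Hochschild homology and density}

\begin{corollary}\label{hh}
In both cases,
$$HH_j(\cH)\simeq\bigoplus_d\ \bigoplus_{r\in R_d}\Omega^j(Y_d^r)^{R_d},$$
where $Y_d^r$ is the fixed locus of $r$. In particular, $G(\R)$ and its motion group have isomorphic Hochschild homology.
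\end{corollary}

\begin{proof}
The homology $HH_*(\cH)$ is that of the dg category of perfect $\cH$-modules, which is $D^b(mod(\g,K))$. By theorem \ref{main}, this category is the increasing union of the subcategories generated by $\Delta_1,\dots,\Delta_n$. Each of these has a finite semiorthogonal decomposition, whose pieces are the perfect modules over $B_1,\dots,B_n$. Hochschild homology is additive for such decompositions, and commutes with increasing unions \cite{Ke}. So $HH_*(\cH)=\bigoplus_dHH_*(B_d)$. Finally, for a finite abelian group $R$ acting on a smooth affine variety $Y$, one has $HH_j(O(Y)\rtimes R)=\bigoplus_r\Omega^j(Y^r)^R$ \cite{Ba}.
\end{proof}

Irreducible $(\g,K)$-modules are admissible, so elements of $\cH$ act on them by operators of finite rank.

\begin{corollary}\label{density}
If $f\in\cH$ has trace zero in every irreducible module, then $f\in[\cH,\cH]$.
\end{corollary}

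\begin{proof}
We first check this for $B=O(Y)\rtimes R$. A class in $B/[B,B]$ is a tuple of functions $a_r\in O(Y^r)^R$. The simple modules are indexed by a point $y\in Y$ and a character $\chi$ of its stabilizer $R_y$. The trace of our class in such a module is $[R:R_y]\sum_{r\in R_y}\chi(r)a_r(y)$. If all these numbers vanish, so do all the $a_r$.

Now suppose that $f\in J_n+[\cH,\cH]$ with $n\geq1$; this holds for large $n$. Since $xe_ny-e_nyxe_n$ is a commutator, $f$ is congruent modulo $J_{n-1}+[\cH,\cH]$ to an element $g\in e_n\cH e_n$. For every simple $B_n$-module $X$, the module $\Delta_n\otimes_{B_n}X$ has an irreducible quotient $V$ with $e_nV=X$. The ideal $J_{n-1}$ kills $V$, so the trace of $g$ in $X$ equals the trace of $f$ in $V$, which is zero. Hence the image of $g$ in $B_n$ lies in $[B_n,B_n]$. This gives $f\in J_{n-1}+[\cH,\cH]$, and we conclude by descending induction.
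\end{proof}

\section{Tempered modules}

In this section we are in the real case. We use one more result of Vogan (\cite[\S\S6.5--6.6]{Vo}, \cite[Chapter XI]{KV}).

\begin{enumerate}[(V3)]
\item The discrete data correspond bijectively to the conjugacy classes of discrete series of Levi subgroups, taken modulo unitary characters of the split center. Let $I$ be unitarily induced from a discrete series corresponding to $d$. Then $I$ has the same $K$-character as $\cL(W)$, where $W$ is any admissible module with $W|_{K_L}=\operatorname{Ind}_M^{K_L}\delta$. Every irreducible summand of $I$ contains a $K$-type from $d$.
\end{enumerate}

Every irreducible tempered module is a summand of such an $I$, and we then say that it belongs to $d$. We write $e_d=\sum_{\tau\in d}e_\tau$.

\begin{corollary}\label{tempered}
Let $\pi,\pi'$ be irreducible tempered modules, belonging to $d,d'$. If $d\ne d'$, then $\Ext^*_{\g,K}(\pi,\pi')=0$. If $d=d'$, then
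$$\Ext^*_{\g,K}(\pi,\pi')=\Ext^*_{B_d}(e_d\pi,e_d\pi').$$
This vanishes unless the simple modules $e_d\pi,e_d\pi'$ lie over the same orbit $R_dy\subset Y_d$. If they are given by characters $\chi,\chi'$ of the stabilizer $R_y$, it equals $\Hom_{R_y}(\chi,\wedge^*T_yY_d\otimes\chi')$.
\end{corollary}

\begin{proof}
We first show that $\pi\simeq\Delta_d\otimes_{B_d}e_d\pi$. Let $P$ be as in the proof of proposition \ref{endo}, and let $\mu$ be a $K_L$-type. By \cite{KR} and (V2), the rank of $\Hom_{K_L}(\mu,P)$ over $S(\fa)^W$ is
$$\sum_{F\in\cF(\delta)}\dim\Hom_M(\mu,F)=[W:W^0_\delta]\,\dim\Hom_M(\mu,\delta).$$
So its rank over $O(Y_d)$ is $\dim\Hom_M(\mu,\delta)$. Put $X_0=B_d\otimes_{O(Y_d)}\C_y$, for any $y\in Y_d$. Then $P\otimes_{B_d}X_0$ restricts to $K_L$ as $\operatorname{Ind}_M^{K_L}\delta$. By (\ref{tensor}) and (V3), $\Delta_d\otimes_{B_d}X_0$ has the $K$-character of $I$.

In particular, $I$ has no $K$-type of norm less than $|d|$. So $X=e_dI$ is a $B_d$-module, and $\dim e_\tau X=\dim e_\tau X_0$ for all $\tau\in d$. The algebra $B_d$ is graded and has finite global dimension, and its part of degree $0$ is spanned by the $e_\tau$. So the $e_\tau B_d$ span $K_0(B_d)$ \cite[\S6]{Q}. By proposition \ref{endo}(c), it follows that $\Delta_d\otimes_{B_d}X$ and $\Delta_d\otimes_{B_d}X_0$ have the same $K$-character. The map $\Delta_d\otimes_{B_d}X\to I$ is surjective by (V3), and hence bijective. Passing to summands proves our claim.

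The case $d=d'$ now follows from theorem \ref{main}(b), and the explicit formula from the Koszul resolution. If $d\neq d'$ and $|d|\le|d'|$, the vanishing follows from the same statement, with $d$ enumerated before $d'$. If $|d|>|d'|$, we pass to contragredients.
\end{proof}

\section{Commuting schemes}

Consider the closed subschemes
$$Z=\{(k,x)\in K\times\p\mid\operatorname{Ad}(k)x=x\},\qquad\mathfrak z=\{(y,x)\in\fk\times\p\mid[y,x]=0\},$$
with the scheme structures given by these equations.

\begin{corollary}\label{reduced}
The rings $O(Z)^K$ and $O(\mathfrak z)^K$ are reduced.
\end{corollary}

\begin{proof}
We use the motion case. Haar measure on $K(\R)$ identifies $\cH$ with $O(K\times\p)$. The space $[\cH,\cH]$ is spanned by the commutators with elements of $S(\p)$ and by the differences $kfk^{-1}-f$, for $k\in K$. The commutator with $a\in S(\p)$ is multiplication by $a(x)-a(k^{-1}x)$. Hence
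$$\cH/[\cH,\cH]=O(Z)^K.$$

An irreducible module is the space of sections of an irreducible equivariant vector bundle on a closed orbit $Kx$, with $x$ in a Cartan subspace defined over $\R$. Let $\sigma$ be its fiber at $x$. By the Frobenius formula, the trace of $f\in O(Z)^K$ in this module is a constant multiple of
$$\int_{K_x\cap K(\R)}f(k,x)\operatorname{tr}\sigma(k)\,dk.$$
This involves only values of $f$ at points of $Z$. So a nilpotent $f$ has all traces zero, and it vanishes by corollary \ref{density}.

Next, let $K$ act on an affine scheme $X$ of finite type, with a fixed point having ideal $\mathfrak m$. The algebra $\bigoplus_j(\mathfrak m^j)^K$ is finitely generated, so the ideals $(\mathfrak m^j)^K$ and $(\mathfrak m^K)^j$ define the same topology. Thus the completion of $O(X)^K$ at $\mathfrak m^K$ is $\varprojlim(O(X)/\mathfrak m^j)^K$.

The exponential map identifies the formal neighbourhood of $(0,0)$ in $\mathfrak z$ with that of $(1,0)$ in $Z$, equivariantly. Indeed, $e^{\operatorname{ad}y}-1$ is $\operatorname{ad}y$ times an invertible power series. So $O(\mathfrak z)^K$ and $O(Z)^K$ have the same completion at these points. It is reduced, being a completion of a reduced algebra of finite type. The graded ring $O(\mathfrak z)^K$ embeds in it.
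\end{proof}

\chapter{Some questions}

We have not settled the following.

\begin{question}
Does $\cC$ preserve finite generation, as asked in \cite[Question 9.1.1]{Y1}? The appendix suggests that, for semisimple $G$ and finitely generated $V$, the module $\cC(V)$ depends only on the largest submodule of $V$ of finite length.
\end{question}

\begin{question}
What are the algebras $B_d$ for non-linear covering groups? Linearity entered through (V1) and (V2).
\end{question}

\appendix

\chapter{The Casselman-Jacquet functor is not exact}\label{app}

In this appendix we disprove \cite[Conjecture 9.1.2]{Y1}. Take $G=SL_2$ and $K=SO_2$, in the real case. Up to a one-dimensional factor, $\cC(V)$ is the space of vectors in the product of the $K$-isotypic components of $V$ which are killed by a power of $e$.

\begin{proposition}
We have $\cC(P_0)=0$. Since $P_0$ surjects onto the trivial module $\C$, and $\cC(\C)\ne0$, the functor $\cC$ is not exact on $mod(\g,K)$.
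\end{proposition}

\begin{proof}
We use the notation (\ref{sl2}), and put $z=h^2+2ef+2fe+1$. Then
$$4ie=x_+-x_--2\kappa,\qquad x_\mp x_\pm=z-(\kappa\pm1)^2.$$
The module $P_0$ is free over $\C[z]$, with basis $v_{\pm2j}=x_\pm^j\otimes1$, $j\ge0$.

It is enough to show that a formal sum $\sum c_nv_n$, with $c_n\in\C[z]$, vanishes if it is killed by $e$. The coefficient of $v_n$ in this equation, for even $n\ge2$, gives
$$c_{n-2}=2n\,c_n+\big(z-(n+1)^2\big)c_{n+2}.$$
Put $D_n=\max(2\deg c_n,\ 2\deg c_{n+2}+1)$, and suppose that $c_n$ or $c_{n+2}$ is non-zero. If $\deg c_{n+2}\ge\deg c_n$, then $\deg c_{n-2}=\deg c_{n+2}+1$. Otherwise $D_n=2\deg c_n$. In both cases $D_{n-2}\ge D_n+1$.

So $D_0\ge n/2$ whenever $c_n\ne0$. Hence $c_n=0$ for large $n$, and by the recursion $c_n=0$ for all $n\ge0$. The coefficients $c_{-n}$ satisfy the same recursion, so they vanish too.
\end{proof}

\end{document}
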